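\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand\bC{{\mathbb C}}
\newcommand\bG{{\mathbb G}}
\newcommand\bP{{\mathbb P}}
\newcommand\bR{{\mathbb R}}
\newcommand\cC{{\mathcal C}}
\newcommand\cE{{\mathcal E}}
\newcommand\cF{{\mathcal F}}
\newcommand\cM{{\mathcal M}}
\newcommand\cN{{\mathcal N}}
\newcommand\cO{{\mathcal O}}
\newcommand\cP{{\mathcal P}}
\newcommand\fg{{\mathfrak g}}
\newcommand\fh{{\mathfrak h}}
\newcommand\tY{\widetilde{Y}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\End{\operatorname{End}}
\newcommand\ev{\operatorname{ev}}
\newcommand\dist{\operatorname{dist}}
\newcommand\tr{\operatorname{tr}}
\renewcommand\Re{\operatorname{Re}}
\newcommand\step[1]{\smallskip\noindent\emph{#1}}

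\title{Stein canonical extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The canonical extensions of compact K\"ahler manifolds generalize the
universal vector extensions of abelian varieties. We show that such an
extension is Stein if and only if the tangent bundle is nef, as
conjectured by Greb--Wong and H\"oring--Peternell. In the projective
case, all examples come from anti-affine groups and flag varieties.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact complex manifold with a K\"ahler form $\omega$.
The class of $\omega$ in $H^1(X,\Omega_X)$ defines a torsor $Z \to X$
under the cotangent bundle, called a \emph{canonical extension} of $X$.
For a flag variety, $Z$ is a closed coadjoint orbit. For an abelian
variety of dimension $g$, it is the universal vector extension: this
algebraic group is anti-affine (all its regular functions are constant),
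but biholomorphic to $(\bC^*)^{2g}$. So $Z$ is Stein in both cases, for
very different reasons. The second example goes back to Serre, and is a
source of counterexamples to Hilbert's fourteenth problem (see
\cite{Ne88,Br09}).

\smallskip

Greb and Wong asked whether $Z$ is Stein exactly when the tangent bundle
$T_X$ is nef, and H\"oring and Peternell stated this as a conjecture
(see \cite{GW20} and \cite[Conj.~1.1]{HP24}). M\"uller proved that
nefness is sufficient, granted a weak form of the Campana--Peternell
conjecture which is now known (see \cite{Mu25,Li26}). In the other
direction, \cite{HP24} shows that $T_X$ is pseudoeffective if $Z$ is
Stein, and treats non-uniruled projective threefolds and most projective
surfaces. The remaining projective surfaces were handled by M\"uller,
and by Denisi and H\"oring in \cite{DH26}.

\smallskip

We prove the conjecture in all dimensions (Theorem \ref{thm:main}):
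\emph{a canonical extension of a compact K\"ahler manifold $X$ is Stein
if and only if $T_X$ is nef}. For projective $X$, this means that a
finite \'etale cover of $X$ is a bundle of flag varieties over an
abelian variety, homogeneous under an anti-affine group (Proposition
\ref{prop:ant}).

\smallskip

One difficulty is that nothing is known a priori about the growth of
holomorphic functions on $Z$. Our main tool, Theorem \ref{thm:pole},
requires no such information. It says that if $Z$ is Stein, then a
function with poles along a $d$-dimensional subvariety of $X$ cannot
have a uniformly positive Levi form in more than $\dim(X) - d$
directions. Its proof combines the generating functions of symplectic
topology (see \cite{LS85,Vi92}) with the index estimate of Andreotti and
Frankel \cite{AF59}. The use of Lagrangian graphs in $Z$ to study
K\"ahler potentials is taken from \cite{Do02}.

\smallskip

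The argument then runs as follows. We show that all rational curves on
$X$ are free, so that $X$ is fibred over a manifold $Y$ without rational
curves. Theorem \ref{thm:pole}, applied to a covering of $X \times X$,
implies that $Y$ is an \'etale quotient of a torus. Applied to a high
power of $X$, it implies that the fibration is numerically flat.

\smallskip

Among the results that we quote, three are taken from recent preprints.
Theorems of Ou and of Cao--P\u{a}un on non-uniruled K\"ahler manifolds
enter in the study of $Y$. Li's theorem that convex rationally connected
manifolds are homogeneous identifies the fibres.

\bigskip

\noindent
{\bf Notation and conventions.}
The manifold $X$ is connected, of dimension $n$. We write
$dd^c = i \partial \bar\partial$. A \emph{flag variety} is a rational
homogeneous projective manifold. A rational curve $f : \bP^1 \to X$ is
\emph{free} if $f^*T_X$ is globally generated. For nef and numerically
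flat bundles we refer to \cite{DPS94}. The bundle of lines in a vector
bundle $E$ is denoted by $\bP(E)$.

For $\lambda \in \bC$, let $Z_\lambda$ be the manifold of
$(1,0)$-covectors $\zeta$ on $X$, with the holomorphic coordinates
$$
(x,p), \qquad p = \zeta - \lambda \, \partial \rho,
$$
where $x$ is a chart on which $\omega = dd^c \rho$. These manifolds form
a holomorphic family; $Z_0$ is the cotangent bundle, and $Z_1 = Z$. For
$\lambda \neq 0$, division by $\lambda$ identifies $Z_\lambda$ with $Z$.
We also view $Z$ as the real cotangent bundle $T^*X$, via
$\zeta \mapsto \zeta + \bar\zeta$. The formation of $Z$ commutes with
products and with finite \'etale covers, so both operations preserve the
Stein property.

\section{Basic properties}

Throughout this section, $Z$ is assumed to be Stein.

\subsection{Rational curves}

The next proof uses Mori's bend-and-break, and a dimension count in the
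spirit of \cite{Ra95}.

\begin{proposition}\label{prop:free}
Every rational curve on $X$ is free.
\end{proposition}

\begin{proof}
Otherwise, let $\delta$ be the least $\omega$-degree of a non-free
rational curve. Let $a \geq 1$ be the largest integer such that $\cO(a)$
is a summand of $f^*\Omega_X$ for some $f$ of degree $\delta$; these
integers are bounded in terms of $\delta$ and the curvature of $X$. Let
$\cM$ be the reduced analytic space of pairs $(f,\xi)$, where $f$ has
degree $\delta$ and $\xi \neq 0$ is a section of $f^*\Omega_X$ vanishing
to order $a$ at $\infty$. By maximality, $\xi$ has no other zero. The
group $\bC^*$ acts on $\cM$ by rescaling the coordinate $t$ of $\bP^1$.

The pairs such that $f(0) \neq f(\infty)$ and $f$ is immersive at
$\infty$ form a non-empty open subset. Fix $(f,\xi)$ in this subset, at
which $\cM$ is smooth and the evaluation $\ev_0 : \cM \to Z_0$ has
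locally constant rank.

\step{Step 1. Near $(f,\xi)$, the pairs $(g,\eta) \in \cM$ with
$g(\infty) = f(\infty)$ and $\ev_0(g,\eta) = \ev_0(f,\xi)$ form a
single $\bC^*$-orbit.}

Consider the analytic space of non-free maps $g$ of degree $\delta$ that
agree with $f$ at $0$ and $\infty$. A stable limit of such maps has only
one non-constant component. Indeed, otherwise all components would be
free, and hence so would be all nearby maps. As $f(0) \neq f(\infty)$,
Gromov compactness shows that our space is compact modulo $\bC^*$. So
its invariant holomorphic functions are locally constant. Let $b(g)$ be
a coordinate of $g'(\infty)$ with $b(f) \neq 0$. Then the functions
$b(g)^j \, g^{(j)}(0)$ are invariant. Thus $g = f$ if $g$ is close to
$f$ and $b(g) = b(f)$. In that case $\eta - \xi$ has $a+1$ zeros, and
hence vanishes.

\step{Step 2. A Lagrangian germ.}

Choose charts at $f(0)$ and $f(\infty)$, the second one being the unit
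ball centred at $f(\infty)$. We may assume that $|f(t)| < 1/4$ for
$|t| \geq 1$. Let $\cN$ be the germ at $(f,\xi)$ of the space of
holomorphic discs $\{ |t| \leq 1 \} \to Z_\lambda$, with $\lambda$
variable, whose expansions on the unit circle have the form
\begin{equation}\label{eqn:lau}
x(t) = \sum_{j \leq a} x_j t^j, \qquad p(t) = \sum_{j \leq 0} p_j t^j.
\end{equation}
In a H\"older space of discs, $\cN$ is the zero set of a holomorphic
Fredholm map of index
$$
\chi(f^*T_X(a)) + \chi(f^*\Omega_X) + 1 = n(a+2) + 1.
$$
So it is an analytic germ whose components have at least that dimension.
The germ of $\cM$ is the locus where $\lambda$, $x_1, \ldots, x_a$ and
$p_0, \ldots, p_{1-a}$ vanish.

Choose a potential $\sigma$ for the pull-back of $\omega$ to the product
of $\cN$ with the disc. The form $p \, dx + \lambda \partial(\rho - \sigma)$
is independent of the chart, and holomorphic. By the mean value property
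in $t$, we obtain
\begin{equation}\label{eqn:lag}
\sum_{j=0}^a p_{-j} \, dx_j - p(0) \, dx(0) = \lambda \, dw
\end{equation}
on $\cN$. Here $w$ is a holomorphic function such that $2 \Re w$ is the
value of $\rho - \sigma$ at $t = 0$ minus its mean over the circle.

In particular, $p(0) \, dx(0)$ vanishes on $\cM$, so that $\ev_0(\cM)$
is a germ of isotropic submanifold. In the coordinates $(x,p)$, choose an
affine Lagrangian subspace $\ell$ which meets it only at $\ev_0(f,\xi)$.
Let $\cN' \subset \cN$ consist of the discs centred on $\ell$. Its
components have dimension at least $r := n(a+1) + 1$. Consider
$$
\Psi = (x_0, \ldots, x_a, p_0, \ldots, p_{-a}, \lambda, w) :
\cN' \longrightarrow \bC^{2r}, \qquad o := \Psi(f,\xi).
$$
The coefficient $p_{-a}$ is not constant along the orbit of $(f,\xi)$.
By Step 1, it follows that $(f,\xi)$ is the only point of $\cN'$ mapped
to the line through $o$ in the direction of $w$. Thus $\Psi$ is finite.
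Its image $\Lambda$ is an analytic subset of a small polydisc centred at
$o$, and meets that line only at $o$. By (\ref{eqn:lag}), $\Lambda$ is
isotropic, and hence Lagrangian, for
$$
\Omega := \sum dp_{-j} \wedge dx_j - d\lambda \wedge dw.
$$

\step{Step 3. Specialization.}

Let $\bC^*$ act on $\bC^{2r}$ with weights $j$, $a-j$, $a$, $0$ on
$x_j$, $p_{-j}$, $\lambda$, $w$. This action fixes $o$ and rescales
$\Omega$. Let $\Lambda_0$ be the fibre at $\varepsilon = 0$ of the
closure of
$$
\{ (q,\varepsilon) ~\vert~ 0 < |\varepsilon| < 1, \;
\varepsilon \cdot q \in \Lambda \},
$$
where $q$ runs over the polydisc. Then $\Lambda_0$ has pure dimension
$r$, contains $o$, and its $\bC^*$-fixed points lie in $\Lambda$.
Moreover, $\Lambda_0$ is Lagrangian. Indeed, $\Omega \wedge d\varepsilon$
vanishes on the normalization of the closure, and there $\varepsilon$ is
a power of a local coordinate at general points of the special fibre.

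If $\lambda$ vanished on $\Lambda_0$, then its Hamiltonian vector field
$\partial/\partial w$ would preserve $\Lambda_0$. The trajectory of $o$
consists of fixed points, so it would lie in $\Lambda$, contradicting
Step 2. Hence there exists $q \in \Lambda_0$ with $\lambda(q) \neq 0$.

This yields a sequence of discs in $\cN'$ and of numbers
$\varepsilon \to 0$, with $\varepsilon^{-1} \cdot \Psi \to q$. Since the
polydisc is small, (\ref{eqn:lau}) extends these discs to
$|t| \leq 1/|\varepsilon|$, with $|x(t)| < 2/3$ for $|t| \geq 1$. On the
new boundary circle, $p = O(|\varepsilon|^a)$, while
$\lambda \sim \lambda(q) \varepsilon^a$. Dividing by $\lambda$, we obtain
discs in $Z$ whose boundaries stay in a compact set. Their centres tend
to infinity, as $\xi(0) \neq 0$. This violates the maximum principle for
a plurisubharmonic exhaustion of $Z$.
\end{proof}

\subsection{Functions with poles}

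\begin{theorem}\label{thm:pole}
Let $M \to X$ be a connected covering, and $V \subset M$ a locally closed
complex submanifold of dimension $d \geq 1$ having a smooth exhaustion
function $\tau$ with $dd^c \tau \leq \omega$. Then there is no continuous
function $u : M \to [-\infty,0]$ with the following properties:

\smallskip

\noindent
{\rm (i)} $P := u^{-1}(-\infty)$ is a proper analytic subset containing
$V$, the function $u$ is smooth outside $P$, and $du$ is bounded on each
set $\{ u \geq -D \}$.

\smallskip

\noindent
{\rm (ii)} For some $D_0 \geq 1$, the form $dd^c u - \omega$ has at least
$n-d+1$ positive eigenvalues at every point where $-\infty < u < -D_0$.
\end{theorem}

\begin{proof}
Assume that $u$ exists. Doubling $u$ and $D_0$, we may replace $\omega$
with $2\omega$ in (ii). We shall study a discrete action functional for
Hamiltonian trajectories that start on the graph of $du$ and end above
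$V$. Objects defined on $X$ or $Z$ are tacitly pulled back to $M$ or
$T^*M$.

\step{Step 1. Auxiliary functions.}

Choose a smooth convex function $\chi$ with $\chi(t) = 0$ for
$t \leq -1$, and $\chi(t) = t$ for $t \geq 1$. For $D \geq D_0 + 1$, set
$$
u_D := \chi(u + D) - D.
$$
This is a smooth function with bounded differential. It satisfies
$\max(u,-D) \leq u_D \leq 0$, and equals $u$ on $\{ u \geq -D_0 \}$.

Let $R$ bound $|du|$ on the latter set. Choose a smooth strictly
plurisubharmonic exhaustion $\varphi$ of $Z$, negative on the covectors
of length at most $R$. Let $H := h \circ \varphi$, where $h$ is smooth,
non-decreasing, zero on $(-\infty,0]$, constant on $[3,\infty)$, and
satisfies $h(1) = 1$ and $h' > 0$, $h'' \geq 0$ on $(0,2)$. Then $H$ is
strictly plurisubharmonic on $\{ 0 < \varphi < 2 \}$.

Next, there is a function $K(z,x')$, defined near the graph of the
projection $Z \to X$, which in every chart has the form
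\begin{equation}\label{eqn:K}
K(z,x') = \rho(x') - \rho(x) +
2 \Re \big( \langle p, x'-x \rangle + k(z,x') \big).
\end{equation}
Here $z = (x,p)$, and $k$ is holomorphic and vanishes to second order on
the graph. Indeed, the local expressions with $k = 0$ differ by the real
part of a cocycle with values in the square of the ideal of the graph.
This cocycle is a coboundary, because the graph is Stein and hence has a
basis of Stein neighbourhoods (see \cite{Si76}).

For a small tangent vector $v$ at $x$, we have
$K(z, \exp v) = z(v) + O(|v|^2)$. Cutting off the remainder, we obtain a
function $r(z,v) = O(|v|^2)$, compactly supported on $T^*X \oplus TX$,
such that $K(z, \exp v) = z(v) + r(z,v)$ for $\varphi(z) \leq 3$ and $v$
small. We may arrange that its derivative along the cotangent fibres
satisfies $|\partial_z r| \leq |v|/2$. Finally, let
$e(v) := \exp(b(|v|) v)$, where $b$ has compact support and equals $1$
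near $0$.

\step{Step 2. The action.}

Fix a large number $D_1$, and then an integer $N$ which is large in terms
of $D_1$. The positive constants $c, C$ below depend on neither of them.
For $D_0 + 1 \leq D \leq D_1$, put $A = A(D) := 2 D_1 e^{D_1 - D}$.

Let $\cP$ be the manifold of sequences $(z_j,v_j)_{1 \leq j \leq N}$,
where
$$
z_j \in T^*_{x_j} M, \quad v_j \in T_{x_j} M, \quad
x_N \in V, \quad x_{j-1} = e(v_j).
$$
Define a function on $\cP$ by
$$
S_D := u_D(x_0) - \sum_{j=1}^N \big( z_j(v_j) + r(z_j,v_j) \big)
+ \frac{A}{N} \sum_{j=1}^N H(z_j) - \tau(x_N).
$$
Parallel transport along the broken geodesic identifies $\cP$ with the
vector bundle $(T^*M \oplus TM)^N \vert_V$. Then $S_D$ is the sum of
$-\tau$, of the non-degenerate quadratic form $-\sum z_j(v_j)$, and of a
bounded function with bounded derivative along the fibres. Since $\tau$
is proper, $S_D$ satisfies the Palais--Smale condition, uniformly in $D$.
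Also,
\begin{equation}\label{eqn:der}
\partial_D S_D = \chi'(u(x_0) + D) - 1 - \frac{A}{N} \sum H(z_j).
\end{equation}

\step{Step 3. At each critical point of $S_D$, either
$\partial_D S_D \leq -c$, or the sum of the Morse index and the nullity
is less than $m := 2nN + 2d$.}

Varying $z_j$ in its fibre gives $|v_j| \leq 2 (A/N) |dH(z_j)|$. So all
$v_j$ are small, and $(x_0,z_1,\ldots,z_N)$ are coordinates near the
critical point. Put $z_0 := du_D(x_0)$ and $v_0 := 0$. For
$0 \leq j < N$, vary $x_j$, moving $z_j$ by parallel transport if
$j \geq 1$. This shows that $z_{j+1} - z_j$ is bounded by a constant
multiple of
$$
(1 + |z_j| + |z_{j+1}|)(|v_j| + |v_{j+1}|) + (A/N) |dH(z_j)|.
$$
As $dH$ has compact support in $Z$, it follows that
\begin{equation}\label{eqn:step}
\dist(z_j,z_{j+1}) \leq \frac{CA}{N}
\big( |dH(z_j)| + |dH(z_{j+1})| \big).
\end{equation}

Suppose first that $\varphi(z_j) \leq 0$ for some $j \geq 0$. Then
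$dH(z_j) = 0$. Since $dH$ is Lipschitz and $A/N$ is small,
(\ref{eqn:step}) forces all $z_i$ to be equal. So $x_0 = x_N \in P$, and
$\partial_D S_D = -1$.

Suppose next that $\varphi(z_j) \geq 2$ for some $j \geq 1$. Consecutive
points are within distance $CA/N$, so that $\varphi(z_i) \geq 1$ for at
least $cN/A$ indices $i$. Then $\partial_D S_D \leq -c$ by
(\ref{eqn:der}). The same holds if $\chi'(u(x_0) + D) \leq 1/2$.

In the remaining case, $0 < \varphi(z_j) < 2$ for all $j \geq 1$.
Moreover, $\varphi(z_0) > 0$, whence $u(x_0) < -D_0$; and
$\chi'(u(x_0) + D) > 1/2$. So $dd^c u_D - \omega$ is positive on a
subspace $\Pi \subset T_{x_0} M$ of codimension $d - 1$. Our coordinates
make $\cP$ locally a complex manifold of dimension $2nN + d$. By
(\ref{eqn:K}), the Levi forms of the terms $K(z_j,x_{j-1})$ telescope:
$$
dd^c S_D = x_0^* (dd^c u_D - \omega)
+ \frac{A}{N} \sum_{j=1}^N z_j^* \, dd^c H
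+ x_N^* (\omega - dd^c \tau).
$$
This form is positive definite on the preimage of $\Pi$, which has
dimension $2nN + 1$. If the real Hessian were non-positive on a subspace
of dimension $m$, i.e., of real codimension $2nN$, then the Levi form
would be non-positive on a complex subspace of codimension at most
$2nN$. This is impossible, and Step 3 follows.

\step{Step 4. Minimax.}

Let $\cP^- \subset \cP$ be the subbundle where each $v_j$ is the vector
dual to $z_j$. It has dimension $m$, and $-S_D$ is an exhaustion function
on it. Consider the locally finite cycles $\cP^- + \partial B$, where $B$
is a finite singular chain modulo $2$. Let $\gamma(D)$ be the infimum,
over these cycles, of the maximum of $S_D$. We claim that
\begin{equation}\label{eqn:bound}
-\infty < \gamma(D) \leq C \quad \text{for all } D, \qquad
\gamma(D_1) \geq -C.
\end{equation}

For the lower bounds, choose $y \in V$ and $v \in T_y M$ such that
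$\exp(tv) \notin P$ for $1/2 \leq t \leq 1$. Choose $R' \geq 1$ such
that $H(z) \geq 1$ for $|z| \geq R'$, and a smooth function $b_1$ with
values in $[0,1]$, equal to $1$ on $[0,R']$ and to $0$ on
$[2R',\infty)$. In the vector bundle $\cP$, the equations
$$
x_N = y, \qquad v_j = b_1(|z_j|) \, v/N
$$
define a closed submanifold $\Sigma$. It meets $\cP^-$ transversally at a
single point, and hence meets each of our cycles. On $\Sigma$, the sum
$\sum (z_j(v_j) + r(z_j,v_j))$ is bounded by $C$, so that $\gamma(D)$ is
finite. Moreover, $x_0 = \exp(tv)$, where $t$ is the mean of the
$b_1(|z_j|)$. If $t \geq 1/2$, then $u_{D_1}(x_0) \geq -C$. Otherwise,
$H(z_j) \geq 1$ for at least half of the indices, and hence
$(A/N) \sum H(z_j) \geq D_1 \geq -u_{D_1}(x_0)$. Thus,
$S_{D_1} \geq -C$ on $\Sigma$.

For the upper bound, replace $u_D$ with $0$. This can only increase the
minimax, which is a critical value by the Palais--Smale condition. Now
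$z_0 = 0$, so all $z_j$ and $v_j$ vanish at a critical point by
(\ref{eqn:step}). Hence all critical values are at most $-\min \tau$.
This proves (\ref{eqn:bound}).

The critical points with values in a bounded interval form a compact
set. So the alternative of Step 3, with $c/2$ in place of $c$, survives
a $C^2$-small perturbation of the family $(S_D)$. After a generic such
perturbation, the relevant critical points are non-degenerate and have
distinct values, except for finitely many $D$ (see \cite{Ce70}). The
function $\gamma$ is continuous. For non-exceptional $D$, it is the value
at a critical point of index $m$, since an $m$-cycle can be pushed below
any other level by adding a boundary. Therefore
$\gamma'(D) = \partial_D S_D \leq -c/2$. For large $D_1$, this
contradicts (\ref{eqn:bound}).
\end{proof}

\subsection{Nef and big classes}

\begin{proposition}\label{prop:big}
Every nef class $\alpha \in H^{1,1}(X,\bR)$ with $\alpha^n > 0$ is
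K\"ahler.
\end{proposition}

\begin{proof}
Assume not, and let $\theta$ be a smooth representative of $\alpha$. By
\cite{DP04,Bo04}, there is a current
$\theta + dd^c \psi \geq 2 \delta \omega$ with analytic singularities,
where $\delta > 0$, whose polar set is the non-K\"ahler locus $E$. By
\cite[Thm.~1.1]{CT15}, $E$ is the union of the positive-dimensional
subvarieties on which $\alpha$ has volume $0$. Hence
$d := \dim(E) \geq 1$, and $\alpha^d \cdot E_i = 0$ for every
$d$-dimensional component $E_i$. Let $S$ be the union of the singular
locus of $E$ and its components of smaller dimension.

For an analytic subset $W$, let $q_W$ be obtained by patching the sums of
squared moduli of local generators of its ideal, as in
\cite[Lem.~2.1]{DP04}. Then $dd^c \log(q_W + t) \geq -C \omega$ for all
$t \geq 0$. Along $W$, the form $dd^c q_W$ is semipositive, with kernel
$T_x W$ at smooth points.

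It suffices to find a smooth function $f$ such that
$$
\eta_f := \delta \omega - \theta + dd^c f
$$
has at least $n-d+1$ positive eigenvalues at every point of $E$. Indeed,
up to an additive constant, $u := (\psi + f)/\delta$ then contradicts
Theorem \ref{thm:pole}, with $M = X$, $V = E \setminus S$ and
$\tau = -\varepsilon \log q_S$.

Choose $0 < \varepsilon < \delta/d$ and a K\"ahler form $\omega'$ in
$\alpha + \varepsilon \omega$. The polynomial
$g(t) := (\alpha + t \omega)^d \cdot E_i$ has non-negative coefficients
and vanishes at $0$. So $g(\varepsilon) \leq \varepsilon g'(\varepsilon)$,
which gives
\begin{equation}\label{eqn:deg}
\int_{E_i} (\delta \omega - \theta) \wedge (\omega')^{d-1} > 0.
\end{equation}
Let $G$ be the compact set of $d$-planes in $T_X$ which are tangent to
$E \setminus S$ or lie over $S$. We claim that for some $f$, the trace of
$\eta_f$ with respect to $\omega'$ is positive on every plane of $G$.

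Otherwise, the Hahn--Banach theorem yields a probability measure $\mu$ on
$G$ such that $\int \tr(\delta \omega - \theta) \, d\mu \leq 0$ and
$\int \tr(dd^c f) \, d\mu = 0$ for all $f$. Take $f = \log(q_W + t)$,
where $\dim(W) < d$. As $t \to 0$, the traces stay bounded below, and
tend to $+\infty$ over the smooth locus of $W$. So $\mu$ has no mass
there. Stratifying $S$, we see that $\mu$ has no mass over $S$. By Weyl's
lemma, $\mu$ is given by a harmonic density $h \geq 0$ on
$E \setminus S$.

We may assume that $q_S \leq 1$. The functions
$\chi_t := \max(0, 1 + t^{-1} \log q_S)$ have compact support in
$E \setminus S$, and tend to $1$ as $t \to \infty$. Their Dirichlet
integrals are $O(1/t)$, by integration by parts and the lower bound for
$dd^c \log q_S$. Since $h$ is harmonic,
$$
\int \chi_t^2 \, |d \log(1+h)|^2 \leq 4 \int |d\chi_t|^2.
$$
So $h$ is locally constant, contradicting (\ref{eqn:deg}). This proves
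the claim.

For such an $f$, the form $\eta_f$ has the required number of positive
eigenvalues on $S$, and hence near $S$. On the rest of $E$, it is
positive in some tangent direction. Adding a large multiple of $q_E$ to
$f$ provides $n-d$ further positive directions.
\end{proof}

\section{Structure}

\subsection{The rational quotient}

We use the main result of \cite{Li26}: \emph{a rationally connected
projective manifold on which every rational curve is free is a flag
variety.}

\begin{proposition}\label{prop:mrc}
If all rational curves on $X$ are free, then there is a locally trivial
fibration $\pi : X \to Y$, where the fibre is a flag variety and $Y$ is a
compact K\"ahler manifold without rational curves.
\end{proposition}

\begin{proof}
Consider the rational quotient of $X$ (see \cite{Ca04}). Its general
fibres are compact and rationally connected, say of dimension $r$, and
it contracts every rational curve through a very general point. We show
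that the foliation which it defines is regular; we may assume that
$r > 0$.

By freeness, the connected components of the space of two-pointed stable
maps of genus $0$ are compact orbifolds. Both evaluations are submersive
on each stratum. Take the component containing a very free curve of a
general fibre. Its image $R \subset X \times X$ is irreducible of
dimension $n + r$, so all fibres of $R$ over $X$ have dimension at least
$r$. Thus, for any $x \in X$, there is an irreducible curve with marked
points $(y,x)$ at which the evaluation map to $X \times X$ has rank
$n+r$. Near this curve the rank is constant, and the image is a manifold
$R'$ whose two projections are submersive.

Let $D$ be a germ of submanifold of dimension $n-r$ at $y$, transversal
to the fibre of $R'$ over $x$. Then $R' \cap (D \times X)$ is the graph
of a submersion from a neighbourhood of $x$ to $D$. Its general fibres
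are open in fibres of the rational quotient. So the foliation is regular
at $x$.

A regular foliation on a compact K\"ahler manifold having a compact
rationally connected leaf is given by a submersion $\pi : X \to Y$ (see
\cite[Cor.~2.11]{Ho07}). The form $\pi_*(\omega^{r+1})$ is K\"ahler. The
fibres are projective and rationally connected, with trivial normal
bundle. So their rational curves are free, and they are flag varieties.
As these are rigid, $\pi$ is locally trivial. Finally, a rational curve
in $Y$ would lift to $X$ by \cite{GHS03}. The lift, being free, would
deform to a curve through a very general point, and hence be contracted
by $\pi$, which is absurd.
\end{proof}

\subsection{The base}

Let $Y$ be a compact K\"ahler manifold of dimension $m$ without rational
curves, and $\beta$ a K\"ahler form on $Y$. Then $K_Y$ is pseudoeffective
by \cite[Thm.~1.1]{Ou25}. Hence so is the determinant of any torsion-free
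quotient of $\Omega_Y$, by \cite[Thm.~1.4]{CP25}. Thus, every saturated
subsheaf of $T_Y$ has non-positive degree, and those of degree $0$ have
$c_1 = 0$. The latter are regular foliations and direct summands of $T_Y$
(see \cite{LPT18} and \cite[Sec.~3]{DPPT24}). Splitting off stable
subsheaves of degree $0$ one at a time, we obtain
\begin{equation}\label{eqn:dec}
T_Y = \cF \oplus \cC \oplus \cE.
\end{equation}
Here $\cF$ is hermitian flat, $\cC$ is polystable with $c_1(\cC) = 0$ and
has no hermitian flat summand, and all non-zero subsheaves of $\cE$ have
negative degree. We equip $\cC$ with a metric of zero mean curvature
(see \cite{UY86}), and $\cE$ with a metric of negative definite mean
curvature (see \cite{LZZ21}).

\begin{lemma}\label{lem:hol}
Let $\fh$ be the complexified holonomy algebra of $\cC$, acting on a
fibre $C$. For any non-zero $z \in C$, there exists $h \in \fh$ with
$\langle hz,z \rangle \neq 0$.
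\end{lemma}

\begin{proof}
The elements of $\fh$ are traceless, as $\det \cC$ is flat. Let
$\fh^{(1)}$ be the space of symmetric bilinear maps
$a : C \times C \to C$ such that $a(v,\cdot) \in \fh$ for all $v$. Write
$C$ as an orthogonal sum of simple $\fh$-modules $C_i$. Then
$a(C_i,C_j) \subset C_i \cap C_j$. Hence
$\fh^{(1)} = \bigoplus \fh_i^{(1)}$, where $\fh_i \subset \fh$ is the
ideal that kills all $C_j$ with $j \neq i$.

The Atiyah class of $T_Y$ is symmetric (see \cite{Ka99}). So that of its
summand $\cC$ lies in $H^1(Y, S^2 \cC^* \otimes \cC)$. This class is
represented by the curvature, which takes values in $\fh$. As parallel
subbundles are holomorphic direct summands, the class comes from the
bundle associated with $\fh^{(1)}$. The values of all $a \in \fh^{(1)}$
span a holonomy-invariant subspace of $C$. Its orthogonal complement
defines a summand of $\cC$ with zero Atiyah class, and hence zero Chern
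classes. This summand is flat by the Kobayashi--L\"ubke inequality, and
so is zero. Thus, $\fh_i^{(1)} \neq 0$ for every $i$.

By a theorem of Cartan (see \cite{KN64}), an irreducible subalgebra
$\fg \subset \mathfrak{gl}(C_i)$ with $\fg^{(1)} \neq 0$ is
$\mathfrak{gl}$, $\mathfrak{sl}$, $\mathfrak{csp}$, $\mathfrak{sp}$, or
else $C_i \oplus \fg \oplus \fg^{(1)}$ is a simple graded Lie algebra.
Apply this to the image $\fg$ of $\fh$. In the last case,
$\tr a(v,\cdot)$ is a perfect pairing between $\fg^{(1)}$ and $C_i$,
which is impossible as it vanishes on $\fh_i^{(1)}$. So the non-zero
traceless ideal $\fh_i$ is $\mathfrak{sl}(C_i)$ or $\mathfrak{sp}(C_i)$.
If $z_i$ is a non-zero component of $z$, we may thus find $h \in \fh_i$
with $hz = z_i$.
\end{proof}

\begin{lemma}\label{lem:fin}
Assume that $N := \cC \oplus \cE$ has rank $r \geq 1$. Then there is a
smooth function $\nu$ on the complement of the zero section of $N$, such
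that $\nu(tz) = \nu(z) + \log |t|^2$ and $dd^c \nu$ has everywhere at
least $r$ positive eigenvalues.
\end{lemma}

\begin{proof}
The form $\Theta := dd^c \log |z|^2$ descends to $\bP(N)$. It is the
orthogonal sum of the Fubini--Study form of the fibres and of a
horizontal form $\Theta_H = - \langle iRz,z \rangle / |z|^2$, where $R$
is the curvature. The trace of $\Theta_H$ is non-negative, and positive
outside $\bP(\cC)$. So $\Theta$ has $r$ positive eigenvalues outside the
compact set $B := \{ \Theta_H = 0 \} \subset \bP(\cC)$.

Denote by $Lf$ the horizontal trace of $dd^c f$. We claim that $Lf > 0$
on $B$ for some smooth function $f$. Otherwise, some probability measure
$\mu$ on $B$ annihilates the image of $L$. A section $s$ of
$\End(S^j \cC)$ defines the function
$\langle s z^j, z^j \rangle / |z|^{2j}$ on $\bP(\cC)$, and these
functions span a dense subspace. Since the mean curvature of $\cC$
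vanishes, $L$ acts on them as a multiple of the connection Laplacian. So
the moments of $\mu$ along the fibres are harmonic sections, and hence
are parallel. It follows that the support of $\mu$ is invariant under
parallel transport. By the Ambrose--Singer theorem,
$\langle \fh z, z \rangle = 0$ for $z$ in this support, contradicting
Lemma \ref{lem:hol}.

For small $\varepsilon > 0$, the form $\Theta + \varepsilon dd^c f$ is
positive on the fibres. Its horizontal Schur complement has trace at
least $\varepsilon Lf - O(\varepsilon^2)$, which is positive on a fixed
neighbourhood of $B$. Thus, $\nu := \log |z|^2 + \varepsilon f$ has the
required properties.
\end{proof}

We now turn to $\cF$, say of rank $k$. Holomorphic forms with unitary
flat coefficients are closed. So, on the universal cover $\tY$, a
parallel orthonormal coframe of $\cF$ is the differential of a map
$v : \tY \to \bC^k$. The dual vector fields are complete and commute.
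This yields an isomorphism
$$
(v,w) : \tY \longrightarrow \bC^k \times W
$$
(see also \cite[Thm.~1.1]{DPPT24}). The group $\Gamma := \pi_1(Y)$ acts
on both factors, and by isometries on the first one.

\begin{lemma}\label{lem:equi}
The translations $g_a$ of $\tY$, where $a \in \bC^k$, have uniformly
bounded differentials with respect to $\beta$.
\end{lemma}

\begin{proof}
The local weights $\psi$ of a positively curved singular metric on $K_Y$
define a measure $\mu = e^\psi |dv \wedge dw|^2$ on $Y$ with bounded
density. By Demailly's theorem \cite{De02}, the current $e^\psi |dw|^2$
is closed (see also \cite[Sec.~3.2]{DPPT24}). So $\mu$ is invariant under
all $g_a$. After rescaling $\mu$, there is by \cite{Ko98} a continuous
function $\phi$ on $Y$ such that $\beta_\phi := \beta + dd^c \phi \geq 0$
and $\beta_\phi^m = \mu$.

Contracting $\beta$ with $\cF$ gives a $\bar\partial$-closed
$(0,1)$-form with values in $\cF^*$. By Hodge theory, it is the sum of a
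closed form and a $\bar\partial$-exact one. Integrating the resulting
formula for the Lie derivatives of $\beta$, we obtain
$g_a^* \beta = \beta + dd^c h_a$, where $h_a(y)$ is a smooth function on
the total space of $\cF$. Thus, $g_a^* \beta_\phi$ and $\beta_\phi$ have
the same Monge--Amp\`ere measure, and differ by $dd^c f_a$, where
$f_a := h_a + \phi \circ g_a - \phi$.

Let $U$ be the closure of the monodromy group of $\cF$ in the unitary
group. The functions $f_{ta}$, $t \in U$, define a continuous function on
the compact manifold $(U \times \tY)/\Gamma$. This manifold is foliated
by the images of $\tY$, and the Haar measure is a transverse invariant
measure. B{\l}ocki's proof of uniqueness for bounded solutions of the
Monge--Amp\`ere equation \cite{Bl03} uses only integration by parts and
the Cauchy--Schwarz inequality. So it applies along the leaves, and shows
that $f_a$ is constant. Therefore
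$$
g_a^* \beta = \beta + dd^c(\phi - \phi \circ g_a).
$$
As $\phi$ is bounded, the masses of the forms $g_a^* \beta$ on all unit
balls of $\tY$ are uniformly bounded.

Each $dg_a$ is bounded. If these bounds are not uniform, rescale at
points where they are nearly attained. In the limit, we obtain a
non-constant holomorphic map $g : \bC^m \to Y$. By Lelong's monotonicity
formula, $g^* \beta$ has mass $O(t^{2m-2})$ on the ball of radius $t$. By
Crofton's formula, $g$ has finite area on almost every line through $0$.
This yields a rational curve in $Y$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:base}
If $Z$ is Stein, then the base $Y$ of Proposition \ref{prop:mrc} is a
finite \'etale quotient of a complex torus.
\end{proposition}

\begin{proof}
If $T_Y = \cF$, this follows from Bieberbach's theorem. So assume that
$N$ has rank $r \geq 1$. Let $\widetilde{X} := X \times_Y \tY$ and
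consider the submersion
$$
q : M := (\widetilde{X} \times \widetilde{X})/\Gamma \longrightarrow
M_0 := (W \times \tY)/\Gamma, \quad
(x_1,x_2) \longmapsto (w \pi(x_1), \pi(x_2)).
$$
The manifold $M$ is a covering of $X \times X$, whose canonical extension
is Stein; we still write $\omega$ for the product form. By Lemma
\ref{lem:equi}, over any compact subset of $M_0$ the differential $dq$ is
bounded and has a bounded right inverse.

The graph of $w$ is a section $\Delta$ of $M_0 \to Y$ with normal bundle
$N$. Let $V := q^{-1}(\Delta)$, a submanifold of codimension $r$ and
positive dimension. For small $\varepsilon > 0$, the function
$\tau := \varepsilon |v \pi(x_1) - v \pi(x_2)|^2$ is an exhaustion of $V$
with $dd^c \tau \leq \omega$.

Identify a neighbourhood of $\Delta$ with one of the zero section of $N$,
by a diffeomorphism over $Y$ which reads $z \mapsto z + O(|z|^2)$ in
holomorphic coordinates $(y,z)$. Let $u_0$ be the pull-back of
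$\nu + e^{\nu/4}$, with $\nu$ as in Lemma \ref{lem:fin}. In these
coordinates,
$$
dd^c u_0 = \Big( 1 + \frac{e^{\nu/4}}{4} \Big) dd^c \nu
+ \frac{e^{\nu/4}}{16} \, i \partial \nu \wedge \bar\partial \nu
+ O(|z|) \Big( |dy|^2 + \frac{|dz|^2}{|z|^2} \Big).
$$
The first term is uniformly positive, for the metric in the last bracket,
on an $r$-dimensional subspace of $\ker(\partial \nu)$. The Euler vector
lies in its kernel, and on that vector the second term has size
$|z|^{1/2}$. So near $\Delta$, the form $dd^c u_0$ dominates a fixed
smooth hermitian metric on a subspace of dimension $r+1$. Modify $u_0$
away from $\Delta$ so that it is non-positive, and zero outside a compact
subset of $M_0$. Then a large multiple of $u_0 \circ q$ contradicts
Theorem \ref{thm:pole}.
\end{proof}

\subsection{Flag bundles over tori}

\begin{proposition}\label{prop:tor}
Let $\pi : X \to A$ be a locally trivial fibration over a complex torus,
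with fibre a flag variety $F$. If $Z$ is Stein, then $\pi_* T_{X/A}$ is
numerically flat.
\end{proposition}

\begin{proof}
We may assume that $g := \dim(A)$ and $r := \dim(F)$ are positive. Let
$\kappa := c_1(T_{X/A})$. The structure group $\Aut(F)$ has finitely many
components and a semi-simple neutral component, so it has no non-zero
real characteristic class of degree $2$. In particular,
$\pi_*(\kappa^{r+1}) = 0$.

Let $\beta$ be a K\"ahler class on $A$. We claim that
$\kappa + t \pi^* \beta$ is K\"ahler for all $t > 0$. This holds for
large $t$. If the claim fails, then $\alpha_0 := \kappa + c \pi^* \beta$
is nef but not K\"ahler for some $c > 0$. Consider
$$
s : X^N \longrightarrow A^{N-1}, \quad
(x_i) \longmapsto \big( \pi(x_i) - \pi(x_N) \big)_{i < N}
$$
and the nef class
$$
\alpha := p_1^* \alpha_0 + \cdots + p_N^* \alpha_0 + s^* \gamma,
$$
where the $p_i$ are the projections and $\gamma$ is a K\"ahler class.
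This class is not K\"ahler, since it restricts to $N \alpha_0$ on the
diagonal.

On the other hand, $\pi_*(e^{\alpha_0}) = b (1 + c \beta + \cdots)$,
where $b > 0$ and the dots stand for terms of higher degree. The fibre
$s^{-1}(0)$ is the $N$-th fibre power of $X$ over $A$. Hence
$$
\int_{s^{-1}(0)} e^\alpha = \int_A \big( \pi_*(e^{\alpha_0}) \big)^N
= b^N \Big( \frac{(cN)^g}{g!} \int_A \beta^g + O(N^{g-1}) \Big),
$$
which is positive for large $N$. So $\alpha$ has positive volume on the
fibres of $s$. As $\alpha - s^* \gamma$ is nef, it has positive volume on
$X^N$. This contradicts Proposition \ref{prop:big} for $X^N$, and proves
the claim.

Thus, $K_{X/A}^{-2}$ has metrics with curvature at least
$-\varepsilon \pi^* \beta$, for all $\varepsilon > 0$. By Berndtsson's
theorem on direct images of adjoint bundles \cite{Be09}, the bundle
$E := \pi_*(K_{X/A}^{-1})$ is nef. Since $c_1(E) = 0$, it is numerically
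flat, and so is $\End(E)$. Finally, the Lie algebra of the reductive
group $\Aut(F)$ acts faithfully on $H^0(F,K_F^{-1})$. So $\pi_* T_{X/A}$
is a direct summand of $\End(E)$.
\end{proof}

\subsection{Classification of Stein canonical extensions}

We can now prove the main result.

\begin{theorem}\label{thm:main}
For a compact K\"ahler manifold $X$, the following are equivalent:

\smallskip

\noindent
{\rm (i)} Some canonical extension of $X$ is Stein.

\smallskip

\noindent
{\rm (ii)} Some finite \'etale cover $X'$ of $X$ is a bundle of flag
varieties $\pi : X' \to A$ over a complex torus, with $\pi_* T_{X'/A}$
numerically flat.

\smallskip

\noindent
{\rm (iii)} $T_X$ is nef.

\smallskip

\noindent
{\rm (iv)} Every canonical extension of $X$ is Stein.
\end{theorem}

\begin{proof}
(i)$\Rightarrow$(ii) By Propositions \ref{prop:free}, \ref{prop:mrc} and
\ref{prop:base}, some finite \'etale cover is a bundle of flag varieties
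over a torus. Apply Proposition \ref{prop:tor} to this cover.

(ii)$\Rightarrow$(iii) The bundle $T_{X'/A}$ is nef, as a quotient of
$\pi^* \pi_* T_{X'/A}$. Since $T_A$ is trivial, $T_{X'}$ is nef, and
hence so is $T_X$.

(iii)$\Rightarrow$(iv) is \cite[Thm.~0.2]{Mu25}. Its hypothesis, that a
nef tangent bundle on a Fano manifold is big, holds by \cite{Li26}.

(iv)$\Rightarrow$(i) is clear.
\end{proof}

\section{Some consequences}

In this section $X$ is projective, so that $Z$ is an algebraic variety.

\subsection{The role of anti-affine groups}

\begin{proposition}\label{prop:ant}
The variety $Z$ is Stein if and only if some finite \'etale cover of $X$
has the form $G \times^H F$, where $G$ is an anti-affine algebraic group,
$G/H$ is an abelian variety, and $F$ is a flag variety with an action of
$H$.
\end{proposition}

\begin{proof}
Assume that $Z$ is Stein, and take $\pi : X' \to A$ as in Theorem
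\ref{thm:main}. This is the Albanese map. Since $T_{X'}$ is nef, we may
assume that it has locally constant transition functions, by results of
Demailly--Peternell--Schneider and Cao (see \cite[Thm.~2.1]{Mu25}). Then
vector fields on $A$ lift, so that $\Aut^0(X')$ acts transitively on $A$.
By the Rosenlicht decomposition (see \cite{Br09}), this group is
generated by a connected affine subgroup and a central anti-affine
subgroup $G$. The former acts trivially on $A$. So $G$ acts transitively,
and $X' = G \times^H F$ for the stabilizer $H$ of a point of $A$.

Conversely, for such a cover, $\pi_* T_{X'/A}$ is invariant under
translations of $A = G/H$. It is therefore an iterated extension of
algebraically trivial line bundles, and Theorem \ref{thm:main} applies.
\end{proof}

\subsection{Hilbert's fourteenth problem}

The next result extends the examples built from universal vector
extensions in \cite{Ne88,Br09}.

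\begin{proposition}
Assume that $Z$ is Stein, and let $U \to Z$ be the $\bG_m$-torsor
associated with an ample line bundle on $X$. Then $U$ is quasi-affine and
Stein. Its ring of regular functions is finitely generated if and only if
$X$ is a flag variety.
\end{proposition}

\begin{proof}
The variety $U$ is affine over the punctured cone of $X$, and is a
principal $\bC^*$-bundle over $Z$. This gives the first assertion. If $X$
is a flag variety, then $Z$ and $U$ are affine (see
\cite[Thm.~1.2]{HP24}).

Conversely, if $\cO(U)$ is finitely generated, then $U$ is open in a
normal affine variety, with complement of codimension at least $2$. As
observed by Neeman, this complement is empty since $U$ is Stein. So
$Z = U/\bG_m$ is affine, and so is its pull-back $Z'$ to the cover
$X' = G \times^H F$. The automorphisms of the torsor $Z'$ that lift
elements of $G$ form an extension of $G$ by a vector group. The largest
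anti-affine subgroup of this extension maps onto $G$, and acts trivially
on the affine variety $Z'$. Hence $G/H$ is a point and $X' = F$. Since
$\chi(\cO_F) = 1$, we conclude that $X = F$.
\end{proof}

\end{document}
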